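\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\bE{{\mathbb E}}
\def\calE{{\mathcal E}}
\def\proofof#1{\medskip\noindent{\bf Proof of #1.}}
\def\done{\hfill$\square$\medskip}

\begin{document}

\title[Multi-type shape theorems with takeovers]{Coexistence and a multi-type
shape theorem for the planar Kordzakhia--Lalley model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the competition model of Kordzakhia and Lalley, species spread at equal
rates both to empty sites and to sites held by their rivals. We prove that on
$\bZ^2$ any finite number of species coexist with positive probability. Even
for two species this was known only under an unverified curvature hypothesis.
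Using also the strict convexity of the limit shape, established in a recent
preprint, we prove the conjecture that the rescaled territories converge.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

In the Richardson model on $\bZ^2$ an empty site becomes occupied at a rate
equal to its number of occupied neighbors, and then stays occupied. The model
has a first-passage percolation (FPP) description. Give the edges independent
exponential weights of mean one, let $T(\pi)$ be the total weight of a path
$\pi$, and let $T(x,y)$ be the least weight of a path from $x$ to $y$. The
cluster grown from the origin up to time $t$ has the law of
$\{x:T(0,x)\le t\}$. Divided by $t$, it converges to the unit ball $S$ of a
norm $\mu$.

H\"aggstr\"om and Pemantle \cite{HP} let several species share this growth,
each site being kept by the first species to reach it. Two equally strong
species then coexist with positive probability \cite{HP,GM05,H}. For an
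isotropic version on the Poisson--Delaunay triangulation, Pimentel \cite{P}
showed that territories are asymptotically cones, and that $k$ seeds on a large
regular polygon are likely to keep one sector each. His argument rests on two
facts. Geodesics are asymptotically straight, in the sense of Newman \cite{N},
and the winner in a given direction can be read from a Busemann function, the
limit of $T(x_1,y)-T(x_2,y)$ as $y\to\infty$ in that direction.

Kordzakhia and Lalley \cite{KL} studied the model in which occupied sites can
also be taken over. Behind the growing front the species then evolve as a voter
model. Passage times no longer decide ownership, so the coexistence proofs
above do not apply. The theorem of \cite{KL} is that two species can coexist
\emph{if $S$ is uniformly curved}. To our knowledge this hypothesis has not been
verified in any dimension $d\ge2$. On the basis of simulations, Kordzakhia and
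Lalley also conjectured that the rescaled territories converge. A recent
preprint \cite{OAI} proves that in the plane $S$ is strictly convex, with a
$C^1$ boundary. That statement is qualitative and does not give uniform
curvature.

We settle both questions in the plane:
\begin{itemize}
\item Any finite number of species coexist with positive probability, each
holding a sector of its own (Theorem \ref{t1}). The proof assumes nothing about
$S$ and does not use \cite{OAI}.
\item Almost surely each species either dies out or has a rescaled territory
that converges to a cone in $S$ (Theorem \ref{t2}). Here we use strict
convexity.
\end{itemize}

The main idea is to show that ancestral lines are nearly straight, as geodesics
are in \cite{P}. We use a linear analogue of the Busemann function in the
direction of $y$, a supporting functional $\ell$ of $S$ at $y$. An ancestor of
a front site $y$ must nearly maximize $\ell$ among the sites occupied in its own
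time. The error in this comparison is a little more than $\mu(y)^{1/2}$, so it
leads from time $t$ back only to a power of $t$, and it has to be repeated about
$\log\log t$ times. Strict convexity would make each resulting change of
direction small, but not summable. We obtain summability from a quantitative
property of $S$ (Theorem \ref{t3}), which takes the place of isotropy in
\cite{P} and of curvature in \cite{KL}.

\subsection{The competition process}
Each ordered pair $(x,y)$ of neighbors in $\bZ^2$ carries an independent rate
one Poisson process of \emph{arrows} $x\to y$. Initially finitely many sites are
occupied, each by one of the species $1,\dots,k$. When an arrow $x\to y$ occurs
and $x$ is occupied, $y$ receives the species of $x$, whatever its previous
state. Let $B_j(t)$ be the set held by species $j$ at time $t$. The union
$\xi_t:=\cup_jB_j(t)$ is the Richardson model.

Distances are measured with $\mu$ unless stated otherwise, and
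$\hat x:=x/\mu(x)$. Since $\mu(1,0)\le1$, neighbors are at distance at most $1$,
and every point of the plane is within distance $1$ of $\bZ^2$.

\begin{theorem}\label{t1}
For every $k\ge2$ there are disjoint nondegenerate arcs $J_1,\dots,J_k$ of
$\partial S$ with the following property. From any finite initial configuration
containing all $k$ species, it happens with positive probability that, for every
$\epsilon>0$ and all large $t$,
\[
\{y\in\bZ^2:\ \hat y\in J_j,\ \epsilon t\le\mu(y)\le(1-\epsilon)t\}
\subseteq B_j(t)\qquad\text{for }j=1,\dots,k.
\]
In particular, all $k$ species survive forever with positive probability.
\end{theorem}

\begin{theorem}\label{t2}
Suppose that $S$ is strictly convex, as is proved in \cite{OAI}. From any
nonempty finite initial configuration, almost surely, there are closed sets
$\Theta_1,\dots,\Theta_k$ covering $\partial S$ such that species $j$ dies out
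if $\Theta_j=\emptyset$, and otherwise
\[
\frac{B_j(t)}{t}\longrightarrow S_j:=\{rv:\ v\in\Theta_j,\ 0\le r\le1\}
\]
in the Hausdorff metric as $t\to\infty$.
\end{theorem}

\begin{remark}
Kordzakhia and Lalley further expected each limit to be a \emph{finite} union of
wedges. We do not prove this, nor that different $S_j$ have disjoint interiors.
Our proof of Theorem \ref{t3} is two-dimensional, and we make no claim for
$d\ge3$.
\end{remark}

\subsection{Flat chords and the straightness of ancestral lines}
For nonzero $x,y\in\bR^2$ define the \emph{sag}
\[
\sigma(x,y):=1-\tfrac12\mu(\hat x+\hat y)\in[0,1].
\]
It is continuous, and it vanishes exactly when the chord $[\hat x,\hat y]$ lies
in $\partial S$. Having small sag turns out to be transitive, up to a fixed
power.

\begin{theorem}\label{t3}
There are $c_*,\delta_*\in(0,1)$ such that, for $0<\delta\le\delta_*$ and
$x,y,z\in\partial S$,
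\[
\sigma(x,y)\le\delta\ \text{ and }\ \sigma(y,z)\le\delta
\quad\Longrightarrow\quad\sigma(x,z)\le\delta^{c_*}.
\]
\end{theorem}

The qualitative content of this statement, that two flat sides of $S$ cannot
meet at a corner, is already implied by \cite{OAI}. What we need is the power
bound. We have not compared our proof with that of \cite{OAI}, and the
techniques may overlap. Its last step lowers the weights in a thin region, a
device used in \cite{NP} and \cite{DEP}, among others.

An \emph{arrow path} is a space-time path that runs forward in time and may jump
only along arrows. The \emph{free walk} from $(y,t)$ runs backward in time and
jumps to the tail of every arrow pointing at its current site. It is a simple
random walk of rate $4$. For $y\in\xi_t$, the \emph{ancestral line} of $(y,t)$
is defined in the same way, except that arrows with an empty tail are ignored.
We write it as a right-continuous arrow path $\gamma$ with $\gamma(t)=y$. Then
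$\gamma(s)\in\xi_s$, and the species is constant along $\gamma$. Controlling
these lines by shape estimates at the front and by random walk estimates behind
it is an idea of \cite{KL}.

For an integer $T$, call the evolution \emph{regular after $T$} if the following
hold whenever $T\le s\le t$:
\begin{itemize}
\item[(R1)] $\{x\in\bZ^2:\mu(x)\le t-t^{3/5}+1\}\subseteq\xi_t
\subseteq\{x:\mu(x)\le t+t^{3/5}\}$;
\item[(R2)] if an arrow path joins $(x,s)$ to $(y,t)$ and $x\in\xi_s$, then
$\mu(y-x)\le t-s+t^{3/5}$;
\item[(R3)] for $y\in\xi_t$, the free walk from $(y,t)$ is within distance
$t^{3/5}$ of $y$ at time $s$.
\end{itemize}
This is the typical behavior (Lemma \ref{lreg}). The next theorem says that a
line first travels with the front, changing its sag very little, and then stays
almost still.

\begin{theorem}\label{t4}
There are $c_0>0$ and $T_0$ with the following property. Suppose the evolution
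is regular after $T\ge T_0$, and let $\gamma$ be the ancestral line of $(y,t)$,
where $t\ge T$. Then there is $\tau\in[T,t]$ such that
$\mu(y-\gamma(\tau))\le t^{3/5}$ and, if $\tau>T$,
\begin{equation}\label{estraight}
\mu(\gamma(s))\ge s-5s^{3/5}\quad\text{and}\quad
\sigma\big(\gamma(s),\gamma(s')\big)\le s^{-c_0}
\qquad\text{for }T\le s\le s'\le\tau.
\end{equation}
\end{theorem}

\subsection*{Overview}
Section \ref{multi} derives Theorems \ref{t1} and \ref{t2} from Theorems
\ref{t3} and \ref{t4}. Section \ref{aux} collects the estimates on passage times
and on the voter model that we use. Theorems \ref{t3} and \ref{t4} are proved in
Section \ref{geo}. Throughout, $c$ and $C$ are positive constants that may change
from line to line. A \emph{supporting functional} at $y\ne0$ is a linear map
$\ell\le\mu$ with $\ell(y)=\mu(y)$.

\section{Proofs of the coexistence and shape theorems}\label{multi}

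\proofof{Theorem \ref{t1}}
By Theorem \ref{t3}, $\sigma=0$ is an equivalence relation on $\partial S$. Its
classes are closed, and $v$ is not equivalent to $-v$. Since $\partial S$ is
connected, there are infinitely many classes. Choose $v_1,\dots,v_k$ in
different classes. By compactness there is $\rho\in(0,\delta_*]$ for which the
closed sets
\[
U_j:=\{v\in\partial S:\sigma(v,v_j)\le\rho^{c_*}\}
\]
are disjoint. Let $J_j$ be an arc around $v_j$ on which
$\sigma(\cdot,v_j)\le\rho/2$. For a large integer $T$ put
\[
A_T:=\{x\in\bZ^2:\mu(x)\le T\},\qquad
V_j:=\{x\in A_T:\mu(x)\ge T/2,\ \hat x\in U_j\}.
\]

Suppose first that the process starts at time $T$ with $\xi_T=A_T$ and
$V_j\subseteq B_j(T)$ for every $j$. By Lemma \ref{lreg}, if $T$ is large then
the evolution is regular after $T$ with probability at least $1/2$. On that
event let $t$ be large, $\hat y\in J_j$ and
$\epsilon t\le\mu(y)\le(1-\epsilon)t$. By (R1), $y\in\xi_t$. Take $\gamma$ and
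$\tau$ from Theorem \ref{t4}. Since $\mu(y-\gamma(\tau))\le t^{3/5}$, we have
$\tau>T$ and $\sigma(\gamma(\tau),v_j)\le\rho$. By \eqref{estraight},
\[
\mu(\gamma(T))\ge T/2\quad\text{and}\quad
\sigma\big(\gamma(T),\gamma(\tau)\big)\le T^{-c_0}\le\rho.
\]
Theorem \ref{t3} gives $\gamma(T)\in V_j$, and so $y\in B_j(t)$.

It remains to reach such a configuration from the given one. Join the origin to
each site of $\cup_jV_j$ by a lattice path that is monotone in both coordinates
and stays within Euclidean distance $2$ of the straight segment. These paths lie
in $A_T$, because $\mu$ is nondecreasing in $|x_1|$ and $|x_2|$. As the $U_j$
are disjoint and closed, there is a square $Q$ centered at the origin, not
depending on $T$, outside which paths with different indices $j$ do not meet.
Enlarge $Q$ so that it contains the initial configuration and has more than $k$
sites. Take $T$ so large that $Q\subseteq\{\mu<T/2\}$.

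Mark one site of each species. A single arrow moves a mark, with its species, to
any unmarked neighboring site. By such moves inside $Q$ any mark can be brought
to any site of $Q$. Indeed, $Q$ is $2$-connected and has an unmarked site, so
the next site on the route can always be vacated by shifting the other marks.
For each of our paths in turn, bring the appropriate mark to the last site of
the path in $Q$, and copy its species along the rest of the path. Finally, fill
the empty sites of the connected set $A_T$ from occupied neighbors.

This finite sequence of arrows produces a configuration of the required kind.
With positive probability, these are exactly the arrows with tail in $A_T$
during the time interval $[0,1]$. The Markov property completes the proof, since
the conclusion is unaffected by a shift of time. \done

For the next proof, the \emph{free evolution} of a set $P$ from time $s$ is the
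family of sets
\[
P_u:=\{y:\text{the free walk from $(y,u)$ is in $P$ at time $s$}\},\qquad u\ge s.
\]
This is the voter model in which a site joins the set at a rate equal to its
number of neighbors inside, and leaves at a rate equal to its number of
neighbors outside. If $P\subseteq B_j(s)$ then $P_u\subseteq B_j(u)$ for all
$u\ge s$, because every arrow with tail in $P_u$ transmits species $j$.

\proofof{Theorem \ref{t2}}
By Lemma \ref{lreg}, almost surely the evolution is regular after some
$T\ge T_0$. Let $\Theta_j$ be the set of $v\in\partial S$ that are limits of
$y_n/t_n$ with $y_n\in B_j(t_n)$ and $t_n\to\infty$. These sets are closed, and
by (R1) they cover $\partial S$.

Suppose that $y_n\in B_j(t_n)$, $t_n\to\infty$ and $y_n/t_n\to w\ne0$. Take
$\gamma_n$ and $\tau_n$ from Theorem \ref{t4}. Then $\gamma_n(\tau_n)/t_n\to w$,
so $\tau_n\to\infty$ by (R1). From (R1) and \eqref{estraight} we get
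$\mu(\gamma_n(\tau_n))/\tau_n\to1$. Hence $\gamma_n(\tau_n)/\tau_n\to\hat w$, so
$\hat w\in\Theta_j$. Since $\mu(w)\le1$, it follows that $w\in S_j$.

If $\Theta_j=\emptyset$, this shows that from some integer time on no site of
species $j$ has an empty neighbor. From that time $B_j$ is a free evolution, and
it dies out by Lemma \ref{lvoter}(i). If $\Theta_j\ne\emptyset$, we have shown
that all limit points of $B_j(t)/t$ lie in $S_j$. It remains to prove that each
point of $S_j$ is approached by $B_j(t)/t$ along all large times.

Let $w\in\Theta_j$, with $\gamma_n,\tau_n$ as above. On each bounded time
interval there are only finitely many possibilities for $\gamma_n$. A
subsequence therefore converges to an ancestral line $\gamma$ of species $j$
defined for all times. By \eqref{estraight} it satisfies
$\mu(\gamma(s))\ge s-5s^{3/5}$ and $\sigma(\gamma(s),w)\le s^{-c_0}$ for $s\ge T$.
By strict convexity, $\sigma(\cdot,w)$ vanishes on $\partial S$ only at $w$. Thus
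\begin{equation}\label{eline}
\gamma(s)/s\to w.
\end{equation}
We must show that this line, however thin its family, leaves descendants all
along the ray.

Fix $v\in\partial S$, $r\in(0,1)$ and $0<\epsilon<(1-r)/2$. Given $t$, put
$t_1:=rt$ and $t_2:=(r+\epsilon)t$. Let $P_{t_1}$ be the set of sites of
$B_j(t_1)$ within distance $\epsilon t/10$ of $t_1v$. For $s\in[t_1,t_2]$ let
$P_s$ be the set of sites whose ancestral line from time $s$ is in $P_{t_1}$ at
time $t_1$. After time $t_2$ continue $P_s$ by the free evolution. Then
$P_s\subseteq B_j(s)$ for all $s\ge t_1$. Let $F_t$ be the event that $P_{t_2}$
has a site within distance $\epsilon t/10$ of $t_2v$, and yet $P_t=\emptyset$.

\begin{claim}\label{cfill}
There is $c=c(\epsilon)>0$ such that $\bP(F_t)\le t^{-c}$ for large $t$.
\end{claim}

On $[t_1,t_2]$ the set $P_s$ has the transition rates of the voter model, with
one exception. For each pair consisting of $x\in P_s$ and an empty neighbor of
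$x$, a rate one transition removing $x$ is missing. Let $H_s$ be the amount of
time in $[t_1,s]$ during which such a pair exists.

Let $\ell$ be a supporting functional at $v$, let $\theta=1/10$, and put
$W_s:=\sum_{x\in P_s}e^{\theta\ell(x)}$. Under the voter rates, $W_s$ has drift
$W_s\sum_e(e^{\theta\ell(e)}-1)\le3\theta^2W_s$, where $e$ runs over the four
unit vectors. The missing transitions add at most $4W_s$, and only while $H_s$
increases. So $W_s\exp(-3\theta^2(s-t_1)-4H_s)$ is a nonnegative local
supermartingale, hence a supermartingale. On $F_t$ we have
$W_{t_2}/W_{t_1}\ge e^{0.08\epsilon t}/(Ct^2)$. Markov's inequality gives
\begin{equation}\label{efill1}
\bP\big(F_t,\ H_{t_2}\le\epsilon t/100\big)
\le Ct^2e^{(-0.08+0.03+0.04)\epsilon t}=Ct^2e^{-\epsilon t/100}.
\end{equation}

Next let $q_u(P)$ be the probability that the free evolution of $P$ is empty
after time $u$, and let $p_u:=1-q_u(\{0\})$. Under the voter rates,
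$q_{t-s}(P_s)$ has no drift. By Lemma \ref{lvoter}(iii), for $x\in P$ and
$u\le t$,
\[
q_u(P\setminus\{x\})-q_u(P)\ge p_u\,q_u(P\setminus\{x\})\ge p_t\,q_u(P).
\]
Each missing transition therefore lowers the drift by at least
$p_tq_{t-s}(P_s)$, and $q_{t-s}(P_s)\exp(p_tH_s)$ is a supermartingale on
$[t_1,t_2]$. Given the evolution up to time $t_2$, the probability that
$P_t=\emptyset$ is $q_{t-t_2}(P_{t_2})$. Hence, by Lemma \ref{lvoter}(ii),
\begin{equation}\label{efill2}
\bP\big(P_t=\emptyset,\ H_{t_2}>\epsilon t/100\big)
\le e^{-p_t\epsilon t/100}\le t^{-c\epsilon}.
\end{equation}
Together, \eqref{efill1} and \eqref{efill2} prove Claim \ref{cfill}.

By the Borel--Cantelli lemma, almost surely $F_t$ occurs for only finitely many
$t$ of the form $(1+\epsilon)^n$. This holds simultaneously for all $j$, all
rational $r,\epsilon$, and all $v$ in a countable dense subset of $\partial S$.
Given $w\in\Theta_j$, choose such a $v$ within distance $\epsilon/20$ of $w$. By
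\eqref{eline}, for large $t$ we have $\gamma(t_1)\in P_{t_1}$, and
$\gamma(t_2)\in P_{t_2}$ is within $\epsilon t/10$ of $t_2v$. So
$P_t\ne\emptyset$ for all large $t=(1+\epsilon)^n$.

For such $t$, $P_s$ is nonempty for every $s\in[t_2,t]$, and by (R2) and (R3) it
lies within distance $2\epsilon t$ of $rtv$. The interval $[t_2,t]$ contains
$[t/(1+\epsilon),t]$. Consequently $B_j(s)/s$ has a point within distance
$C\epsilon$ of $rw$ for all large $s$. As $\epsilon$ is arbitrary and the points
$rw$ are dense in $S_j$, the theorem follows. \done

\section{Auxiliary results}\label{aux}

\subsection{Fluctuations of passage times}
We use the moderate deviation estimate of Kesten \cite{K} and Alexander
\cite{A}, in the form stated in \cite[Proposition 2.2]{GM08}. For each
$\eta\in(0,1/2)$, with probability at least $1-Ce^{-ct^\eta}$,
\[
\{x\in\bZ^2:\mu(x)\le t-t^{1/2+\eta}\}\subseteq\{x:T(0,x)\le t\}
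\subseteq\{x:\mu(x)\le t+t^{1/2+\eta}\}.
\]

\begin{lemma}\label{lfluc}
For each $\eta\in(0,1/2)$ there is $c>0$ such that, for large $L$, with
probability at least $1-e^{-L^c}$,
\[
|T(x,y)-\mu(y-x)|\le L^\eta\big(1+\mu(y-x)^{1/2}\big)
\quad\text{for all sites $x,y$ with }\mu(x),\mu(y)\le L.
\]
\end{lemma}

\proofof{Lemma \ref{lfluc}}
Put $d=\mu(y-x)$. If $d\ge L^{\eta/2}$, apply the estimate above with exponent
$\eta/2$ at the times $d\pm2d^{(1+\eta)/2}$. If $d<L^{\eta/2}$, bound $T(x,y)$ by
the weight of a fixed path with $O(L^{\eta/2})$ edges. This exceeds $L^\eta$ with
probability at most $e^{-cL^\eta}$. Now sum over the $O(L^4)$ pairs. \done

\subsection{Regular evolutions}

\begin{lemma}\label{lreg}
Let the process start either from a fixed nonempty finite set at time $0$, or
from $A_T=\{x\in\bZ^2:\mu(x)\le T\}$ at time $T$. In both cases, the probability
that the evolution is regular after $T$ tends to $1$ as $T\to\infty$.
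\end{lemma}

\proofof{Lemma \ref{lreg}}
For a large integer $n$, the following statements hold for all sites $x$ with
$\mu(x)\le3n$, except with probability $e^{-n^c}$.
\begin{itemize}
\item[(a)] For all integers $m\in[0,n]$ and all $u\in[0,2n]$, the set reached at
time $m+u$ by arrow paths from $(x,m)$ lies between the lattice balls about $x$
of radii $u\mp n^{3/5}/4$.
\item[(b)] The free walk from $(x,n)$ stays within $n^{3/5}/4$ of $x$ down to
time $0$.
\item[(c)] No arrow path with more than $n^{3/5}/4$ jumps during $[n,n+1]$ ends
at $x$.
\end{itemize}
Statement (a) follows from Lemma \ref{lfluc} with $L=Cn$ and $\eta=1/20$, since
the reached set is a Richardson cluster. Statement (b) is the usual deviation
bound for simple random walk. For (c), the expected number of chains of $i$
successive arrows ending at $x$ in a unit time interval is $4^i/i!$.

Assume (a)--(c) for all $n\ge T$, and take $n=\lfloor t\rfloor$. The set $\xi_t$
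is the union of the clusters reached from the initial sites, so (a) gives (R1).
For the inner bound in the second case, note that each site $y\notin A_T$ is
within distance $\mu(y)-T+2$ of $A_T$. An arrow path from $(x,s)$ extends back to
$(x,\lfloor s\rfloor)$, so (a) also gives (R2). Finally, (b) and (c) give (R3).
\done

\subsection{The voter model}
Recall that $q_u(P)$ is the probability that the free evolution of a finite set
$P$ is empty after time $u$, and that $p_u=1-q_u(\{0\})$.

\begin{lemma}\label{lvoter}
\begin{itemize}
\item[(i)] The free evolution of a finite set is eventually empty, almost surely.
\item[(ii)] $p_u$ is nonincreasing, and $p_u\ge c(\log u)/u$ for $u\ge2$.
\item[(iii)] If $x\in P$, then $q_u(P)\le(1-p_u)\,q_u(P\setminus\{x\})$.
\end{itemize}
\end{lemma}

\proofof{Lemma \ref{lvoter}}
The size of the free evolution is a nonnegative integer-valued martingale that
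keeps jumping until it vanishes. This gives (i). The lower bound in (ii) is a
theorem of Bramson and Griffeath \cite{BG}.

Part (iii) is a negative correlation inequality of Arratia \cite{Ar}, whose
proof we recall. Run the voter model with opinions $+1$ on $P\setminus\{x\}$,
$-1$ at $x$, and $0$ elsewhere. This process is monotone and jumps only between
comparable states. By Harris' theorem \cite[Theorem II.2.14]{L}, its law at time
$u$ has positive correlations. The absence of $+1$ is a decreasing event and the
absence of $-1$ is an increasing one. So the probability of both is at most the
product of their probabilities. \done

\section{Flat chords and ancestral lines}\label{geo}

\subsection{Two flat sides cannot meet at a corner}
In this part we prove Theorem \ref{t3}, with $c_*=1/7000$. Put
\[
M:=\delta^{-1/7},\qquad\Lambda:=M^{1/1000}=\delta^{-c_*}.
\]
Suppose that $u_-,u_0,u_+\in\partial S$ satisfy $\sigma(u_0,u_\pm)\le\delta$ and
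$\sigma(u_-,u_+)>1/\Lambda$. We derive a contradiction once $M$ exceeds an
absolute constant. All constants in this part are absolute, and an event is
\emph{likely} if its probability is at least $1-e^{-M^c}$.

The two flat sides imply that paths in a narrow strip are seldom much faster
than $\mu$ predicts (Claim \ref{cdef}). The corner forces some paths in very
narrow strips to be almost as fast as predicted (Claim \ref{cthin}). A small
decrease of the weights then shows that these facts are incompatible.

\medskip\noindent{\bf Coordinates.}
Let $\ell_\pm$ be a supporting functional at $u_0+u_\pm$. Then $\ell_\pm(u_0)$
and $\ell_\pm(u_\pm)$ lie in $[1-2\delta,1]$. Since
$\ell_\pm(u_-+u_+)<2-2/\Lambda$, we also have
$\ell_\pm(u_\mp)<1-2/\Lambda+2\delta$. Define
\[
f:=\tfrac12(\ell_++\ell_-),\qquad h:=\ell_+-\ell_-.
\]
Thus $|f|\le\mu$, $|h|\le2\mu$, and
\[
f(u_0)\ge1-2\delta,\qquad|h(u_0)|\le2\delta,\qquad\pm h(u_\pm)\ge1/\Lambda.
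\]
We regard $f$ as the position along $u_0$ and $h$ as the position across it.
Any prescribed values of $(f,h)$ are attained by a lattice point, up to errors
of at most $1$ and $2$ respectively.

Write $v=\alpha u_0+\beta u_+$. By Cramer's rule,
\[
\alpha=\frac{f(v)h(u_+)-h(v)f(u_+)}{\Delta},\qquad
\beta=\frac{f(u_0)h(v)-h(u_0)f(v)}{\Delta},
\]
where $\Delta=f(u_0)h(u_+)-h(u_0)f(u_+)\ge h(u_+)/2$. Since
$\mu(v)\le|\alpha|+|\beta|$, it follows that
\begin{equation}\label{enorm}
\mu(v)\le3|f(v)|+4\Lambda|h(v)|.
\end{equation}
If $h(v)\ge1$ and $\Lambda h(v)\le f(v)\le M^6$, then $\alpha,\beta\ge0$, and so
$\mu(v)\le\ell_+(v)/(1-2\delta)$. The same holds on the other side of $u_0$.
Therefore
\begin{equation}\label{echeap}
\mu(v)\le\ell_\pm(v)+1\qquad\text{if }\pm h(v)\ge1\text{ and }
\Lambda|h(v)|\le f(v)\le M^6.
\end{equation}

For a lattice path $\pi$ from $x$ to $y$ define the two \emph{excesses}
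\[
E_\pm(\pi):=T(\pi)-\ell_\pm(y-x).
\]
They are additive under concatenation, and
\begin{equation}\label{eid}
E_-(\pi)-E_+(\pi)=h(y-x),\qquad
\tfrac12\big(E_+(\pi)+E_-(\pi)\big)=T(\pi)-f(y-x).
\end{equation}
Let $G:=\{x\in\bZ^2:\mu(x)\le M^6\}$. Let $\calE$ be the event that
\[
|T(x,y)-\mu(y-x)|\le\Lambda\big(1+\mu(y-x)^{1/2}\big)\qquad\text{for all }x,y\in G.
\]
It is likely, by Lemma \ref{lfluc}. On $\calE$, every path $\pi$ with endpoints
$x,y\in G$ satisfies
\begin{equation}\label{elow}
E_\pm(\pi)\ge-\Lambda\big(1+\mu(y-x)^{1/2}\big).
\end{equation}

\medskip\noindent{\bf Deficits are small.}
A \emph{cell} is a lattice translate of
\[
R(n,w):=\{v\in\bZ^2:|f(v)|\le2n,\ |h(v)|\le w\}.
\]
Its \emph{waist} is the corresponding translate of
$\{v\in R(n,w):|f(v)|\le2\}$. The \emph{deficit} $D(R)$ of a cell $R$ is the
largest of $0$ and the numbers $-E_\pm(\pi)$, over both signs and all paths
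$\pi$ in $R$ that start or end in the waist. Disjoint cells have independent
weights.

\begin{claim}\label{cdef}
For $1\le n,w\le M$ and $0<b\le M$,
\[
\bP\big(D(R(n,w))\ge b\big)\le4\Lambda^6w/b^2.
\]
In particular, $\bE\min\{D(R(n,w)),M\}\le4\Lambda^3\sqrt w$.
\end{claim}

Call a path \emph{fast} if it lies in a translate of $R=R(n,w)$, starts in the
waist of that translate, and has $E_+\le-b$. Let $q$ be the probability that $R$
contains such a path starting in its own waist. It suffices to prove
$q\le\Lambda^6w/b^2$. Indeed, the other sign is treated in the same way, and the
map $v\mapsto-v$ followed by reversal of paths exchanges starting and ending in
the waist without changing excesses.

Suppose that $q>\Lambda^6w/b^2$, so that $b>\Lambda^3$. Put
\[
K:=\lceil\Lambda/q\rceil,\qquad L:=\Lambda^2Kw<2\Lambda^{-3}b^2\le M^2.
\]
Choose sites $a_1,\dots,a_K$ with $|f(a_i)-L|\le1$ and $|h(a_i)-7iw|\le2$. The
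cells $a_i+R$ are disjoint, and $(1-q)^K\le e^{-\Lambda}$. By a union bound it
is likely that, for every $x\in G$, one of the cells $x+a_i+R$ contains a fast
path starting in its waist. Fix a configuration in which this event and $\calE$
both occur.

Any point $v$ in the waist of $a_i+R$ has $|f(v)-L|\le3$ and
$4w\le h(v)\le10Kw$. So \eqref{echeap} applies to $v$, and $\mu(v)\le4L$ by
\eqref{enorm}. If $\mu(x)\le M^6/2$, the geodesic from $x$ to the start of the
fast path therefore has
\[
E_+\le1+\Lambda(1+2\sqrt L)\le b/2.
\]
Following this geodesic and then the fast path gives a path from $x$ with
$E_+\le-b/2\le-1$ and displacement at most $CM^2$. Start at the origin and
repeat this $\lfloor M^3\rfloor$ times. The result is a path with
$E_+\le-\lfloor M^3\rfloor$ and displacement at most $CM^5$, contradicting
\eqref{elow}. This proves the tail bound in Claim \ref{cdef}, and integration
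gives the bound on the mean.

\medskip\noindent{\bf Trunks contain thinner trunks.}
A path from $v$ to $y$ is an \emph{$(N,w)$-trunk} if $f(y-v)\ge N$ and each of
its initial segments has $|E_+|\le w$ and $|E_-|\le w$. Every subpath of a trunk
has $|E_\pm|\le2w$. By \eqref{eid}, the trunk stays in $\{x:|h(x-v)|\le2w\}$, and
$f$ never decreases by more than $2w$ along it.

Let $w\ge\Lambda$ and $10w^{3/2}\le N\le M$. Put $K:=\lfloor\sqrt w\rfloor$ and
$n:=N/K\ge10w$. Fix sites $z_0=0,z_1,\dots,z_K$ with $|f(z_i)-in|\le1$ and
$|h(z_i)|\le2$, and set
\[
R_i(v):=v+z_i+R(n,3w).
\]
The cells $R_i(v)$ and $R_j(v)$ are disjoint if $|i-j|\ge5$.

\begin{claim}\label{cthin}
The following event is likely. For every $v\in G$ at which an $(N,w)$-trunk
starts, at least $K/2$ of the cells $R_0(v),\dots,R_{K-1}(v)$ contain an
$(n-1,\Lambda^4\sqrt w)$-trunk starting in their waist.
\end{claim}

Put $D_i:=\min\{D(R_i(v)),2w\}$. By Claim \ref{cdef},
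$\bE D_i\le7\Lambda^3\sqrt w$. Let $Z$ be the sum of the $D_i$, $0\le i\le K$,
over one residue class modulo $5$. Its terms are independent. Since
$e^x\le1+2x$ on $[0,1]$ and $K+1\le2\sqrt w$, we get
$\bE e^{Z/(2w)}\le e^{14\Lambda^3}$. Thus
$\bP(Z>30\Lambda^3w)\le e^{-\Lambda^3}$, and it is likely that
\begin{equation}\label{esum}
\sum_{i=0}^KD_i\le150\Lambda^3w\qquad\text{for all }v\in G.
\end{equation}

Assume \eqref{esum}, and let $\pi$ be an $(N,w)$-trunk starting at $v$. For
$0\le i\le K$ let $x_i$ be the first point of $\pi$ with $f(x_i-v)\ge in$. It
lies in the waist of $R_i(v)$. Let $\pi_i$ be the part of $\pi$ from $x_i$ to
$x_{i+1}$. Along $\pi_i$ the value of $f(\cdot-v)$ stays in
$[in-2w,(i+1)n+1]$. So $\pi_i$ lies in both $R_i(v)$ and $R_{i+1}(v)$, and
$f(x_{i+1}-x_i)\ge n-1$.

An initial segment $\pi'$ of $\pi_i$ starts in the waist of $R_i(v)$, and the
rest of $\pi_i$ ends in the waist of $R_{i+1}(v)$. Both pieces have excesses at
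least $-2w$. Hence
\[
-D_i\le E_\pm(\pi')\le E_\pm(\pi_i)+D_{i+1}.
\]
In particular $E_\pm(\pi_i)+D_i\ge0$, and $|E_\pm(\pi')|\le Y_i$, where
\[
Y_i:=\big(E_+(\pi_i)+D_i\big)+\big(E_-(\pi_i)+D_i\big)+D_i+D_{i+1}.
\]
Since $\pi$ is a trunk, $\sum_{i<K}E_\pm(\pi_i)\le w$. With \eqref{esum} this
gives $\sum_{i<K}Y_i\le602\Lambda^3w$. So at least half of the nonnegative
numbers $Y_i$ are at most $1204\Lambda^3w/K\le\Lambda^4\sqrt w$. The
corresponding paths $\pi_i$ are the required trunks, which proves Claim
\ref{cthin}.

\proofof{Theorem \ref{t3}}
Let $y$ be a site within distance $1$ of $(M+3)u_0$. Then $f(y)\ge M$. On
$\calE$ the geodesic from $0$ to $y$ stays in $\{\mu\le2M\}$ and has
$E_\pm\le3+2\Lambda\sqrt M$. Apply \eqref{elow} to each initial segment and to
its complement. This shows that the geodesic is an $(M,\Lambda^2M^{1/2})$-trunk.
By Claim \ref{cthin}, it is therefore likely that some $(N_1,w_1)$-trunk starts
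in $G$, where
\[
N_1:=\tfrac12\Lambda^{-1}M^{3/4},\qquad w_1:=\Lambda^5M^{1/4}.
\]

Apply Claim \ref{cthin} again, now to $(N_1,w_1)$. The parameters are
\[
K_1=\lfloor\Lambda^{5/2}M^{1/8}\rfloor,\qquad
n_1=N_1/K_1\ge\tfrac12\Lambda^{-7/2}M^{5/8},\qquad
w_2:=\Lambda^4\sqrt{w_1}=\Lambda^{13/2}M^{1/8}.
\]
Let $R:=R(n_1,3w_1)$, and let $q$ be the probability that $R$ contains an
$(n_1-1,w_2)$-trunk starting in its waist. It is likely that, for some $v\in G$,
at least $K_1/2$ of the cells $R_i(v)$ have this property. In that case at least
$K_1/10$ of them lie in one residue class modulo $5$. By independence, the
probability of this is at most $CM^{12}2^{K_1}q^{K_1/10}$. If $q\le2^{-20}$ this
tends to zero, which is impossible. Hence
\begin{equation}\label{eq}
q>2^{-20}.
\end{equation}

By \eqref{enorm}, $R$ lies within distance $C\Lambda w_1$ of the segment
$[-2n_1u_0,2n_1u_0]$. It therefore has $m\le C\Lambda w_1n_1$ edges. Multiply
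their weights by $1-\theta$, where $\theta:=m^{-1/2}$. A trunk $\pi$ as above has
$T(\pi)\ge n_1-1-w_2\ge n_1/2$ by \eqref{eid}. After the change its excess is
\[
E_+(\pi)\le w_2-\theta n_1/2\le\Lambda^{13/2}M^{1/8}-c\Lambda^{-5}M^{3/16}
\le-M^{1/6}.
\]
So the event $F:=\{D(R)\ge M^{1/6}\}$ has probability at least $q$ under the new
weights. The density of the new law with respect to the original one has second
moment $(1-\theta^2)^{-m}\le4$. By the Cauchy--Schwarz inequality and Claim
\ref{cdef},
\[
q^2\le4\,\bP(F)\le48\Lambda^6w_1M^{-1/3}=48\Lambda^{11}M^{-1/12}.
\]
The right-hand side tends to zero as $M\to\infty$, contradicting \eqref{eq}.
\done

\subsection{Chains of flat chords}
Each use of Theorem \ref{t3} costs a factor $c_*$ in the exponent. Applied one
step at a time, this would be too costly. We group the steps dyadically instead,
in the manner of the classical chain argument for quasi-metrics \cite{F}.

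\begin{lemma}\label{lchain}
There are $c_1,\delta_1>0$ such that the following holds for
$0<\delta\le\delta_1$ and every $n$. If $x_0,\dots,x_n$ are nonzero and
$\sigma(x_i,x_{i+1})\le\delta^{(4/3)^i}$ for $0\le i<n$, then
$\sigma(x_0,x_n)\le\delta^{c_1}$.
\end{lemma}

\proofof{Lemma \ref{lchain}}
Put
\[
c_1:=\min_{j\ge0}\,c_*^{2j+1}(4/3)^{2^j-1}>0,
\]
and choose $\delta_1$ with $\delta_1^{c_1}\le\delta_*$. All the bounds below are
at most $\delta^{c_1}$, so Theorem \ref{t3} applies to them. By repeating the
last point we may assume $n=2^J-1$. Write $y_j:=x_{2^j-1}$ for $0\le j\le J$.

There are $2^j$ steps between $y_j$ and $y_{j+1}$, each with sag at most
$\delta^{(4/3)^{2^j-1}}$. Merging neighboring steps in pairs $j$ times gives
\[
\sigma(y_j,y_{j+1})\le\delta^{c_*^j(4/3)^{2^j-1}}\le\delta^{c_1c_*^{-j-1}}.
\]
Downward induction on $j$, with one more use of Theorem \ref{t3} at each stage,
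gives $\sigma(y_j,y_J)\le\delta^{c_1c_*^{-j}}$. Take $j=0$. \done

\subsection{Straightness of ancestral lines}

\proofof{Theorem \ref{t4}}
Let $d(s):=s-\mu(\gamma(s))$ be the depth of the line behind the front. It is
right-continuous, with jumps of size at most $1$. Let $\tau$ be the first
$s\in[T,t]$ with $d(s)\ge4s^{3/5}$, and let $\tau:=t$ if there is none.

Suppose that $d(s)\ge s^{3/5}$ throughout an interval $[\tau,s']$. By (R1), all
neighbors of $\gamma(s)$ are then occupied at each such time $s$. On that
interval $\gamma$ thus coincides with the free walk from $(\gamma(s'),s')$, and
(R3) gives
\begin{equation}\label{efrozen}
\mu\big(\gamma(s')-\gamma(\tau)\big)\le(s')^{3/5}.
\end{equation}
If $\tau<t$, we claim that $d(s)\ge2s^{3/5}$ on all of $[\tau,t]$. Otherwise let
$s'$ be the infimum of the times at which this fails. Then
$d(s')\le2(s')^{3/5}$, and \eqref{efrozen} applies at $s'$. For $T_0$ large it
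gives
\[
d(s')\ge4\tau^{3/5}+(s'-\tau)-(s')^{3/5}\ge3(s')^{3/5},
\]
a contradiction. So \eqref{efrozen} holds with $s'=t$, which is the first
assertion of the theorem.

Now let $\tau>T$. For $s\in[T,\tau]$ we have $d(s)\le4s^{3/5}+1$, which gives the
first inequality in \eqref{estraight}. Let $T\le s\le s'\le\tau$ with
$s'\le s^{4/3}$. Write $x=\gamma(s)$ and $x'=\gamma(s')$, and let $\ell$ be a
supporting functional at $x'$. By (R2) and (R1),
\begin{align*}
\ell(x)&\ge\mu(x')-\mu(x'-x)\\
&\ge\big(s'-5(s')^{3/5}\big)-\big(s'-s+(s')^{3/5}\big)\\
&\ge\mu(x)-7(s')^{3/5}.
\end{align*}
This is the Busemann-type comparison described in the introduction. Since
$\mu(x)\ge s/2$ and $\ell(\hat x')=1$, for $T_0$ large it yields
\begin{equation}\label{estep}
\sigma(x,x')\le\tfrac12\big(1-\ell(\hat x)\big)\le7s^{-1/5}\le s^{-1/6}.
\end{equation}

For arbitrary $T\le s\le s'\le\tau$, put $s_i:=\min\{s^{(4/3)^i},s'\}$. By
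\eqref{estep}, the points $\gamma(s_i)$ satisfy the hypothesis of Lemma
\ref{lchain} with $\delta=s^{-1/6}$. Hence
$\sigma(\gamma(s),\gamma(s'))\le s^{-c_1/6}$, and the theorem holds with
$c_0=c_1/6$. \done

\end{document}
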